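# The simply connected group of type $E_7$ as a geometric monodromy group for $\mathrm{Gal}(\overline{\mathbb Q}/\mathbb Q)$

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every odd prime $l$ we construct representations $\mathrm{Gal}(\overline{\mathbb Q}/\mathbb Q)\to E_7^{sc}(\overline{\mathbb Q}_l)$ that have Zariski-dense image and are geometric in the sense of Fontaine and Mazur. They occur in a one-parameter family. It follows that, for almost all $l$, the double cover $2.E_7(l)$ is the Galois group of a regular extension of $\mathbb Q(T)$. The family is a Mellin transform of a rank 12 sheaf on $\mathbb G_m$ that is rigid as an $E_7$-object for multiplicative convolution.

## 1. Introduction

Let $G$ be a connected reductive group, $l$ a prime, and $\Gamma_{\mathbb Q}=\mathrm{Gal}(\overline{\mathbb Q}/\mathbb Q)$. Tang [Tan] considers two questions about continuous homomorphisms $\rho:\Gamma_{\mathbb Q}\to G(\overline{\mathbb Q}_l)$.

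Question 1: Can $\rho$ have Zariski-dense image?

Question 2: Can such a $\rho$ also be *geometric*, that is, unramified almost everywhere and de Rham at $l$?

He answers Question 1 affirmatively for large $l$, imposing no condition at $l$. He also observes that standard conjectures force a negative answer to Question 2 for $\mathrm{SL}_2$, because complex conjugation cannot be odd there.

The group $E_7^{sc}$ has the same defect. Oddness would require complex conjugation to have a centralizer of dimension 63, whereas every involution of $E_7^{sc}$ has a centralizer of dimension at least 69. The geometric lifting theorems of [Pat] and [FKP] therefore do not apply. We show that the answer to Question 2 is nevertheless affirmative.

**Theorem 1.1** (Main Theorem). *For every odd prime $l$ there are infinitely many non-conjugate geometric representations*
$$\rho:\Gamma_{\mathbb Q}\to E_7^{sc}(\overline{\mathbb Q}_l)$$
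*with Zariski-dense image. The same holds for any product of copies of $E_7^{sc}$.*

These representations are specializations of a single family. For $d\in\mathbb Q^\times$ put $B_d=\{T\in\mathbb G_m:(dT^2)^6\ne1\}$.

**Theorem 1.2.** *For every odd prime $l$ there are $d\in\mathbb Q^\times$ and a lisse $\overline{\mathbb Q}_l$-sheaf of rank 56 on $B_d$, over $\mathbb Q$, whose geometric and arithmetic monodromy groups are both Zariski-dense subgroups of $E_7^{sc}$. Its stalks at rational points are geometric.*

**Theorem 1.3.** *For all but finitely many $l$, both monodromy groups in Theorem 1.2 are equal to $E_7^{sc}(\mathbb Z_l)$, up to conjugation. Hence $E_7^{sc}(\mathbb Z_l)$ and $E_7^{sc}(\mathbb F_l)=2.E_7(l)$ are Galois groups of regular extensions of $\mathbb Q(T)$, and are Galois groups over $\mathbb Q$.*

**Remark 1.4.** The hypothesis $l\neq2$ is used only for the integrality in Proposition 2.9. The Fontaine–Mazur conjecture predicts that our representations occur in the cohomology of varieties. We do not prove this.

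Motivic families with group $G_2$ were found by Dettweiler and Reiter [DR], and with groups $E_7^{ad}$ and $E_8$ by Yun [Yun]. Patrikis [Pat] treats the adjoint exceptional groups, with an $L$-group in type $E_6$, by deformation theory. For motives of type $E_6$ see [BCE] and [KLM]. Rigid triples realize $E_8(l)$ and $F_4(l)$ over $\mathbb Q$ ([GM], [GLY]), and [GM] explains why that approach fails for $E_7$. To our knowledge, Question 2 for $E_7^{sc}$ was open for every $l$.

We now sketch the proof. As in the rigidity method [Ka2], we descend a sheaf to $\mathbb Q$ by showing that Galois-invariant data determine it. Here, however, $E_7$ enters as the Tannakian group of a perverse sheaf under convolution on $\mathbb G_m$ ([GL], [Ka3]). We construct such a sheaf $\mathcal E_t$, of generic rank 12, with singular points
$$t^{-1},\quad \mu_3,\quad t\mu_3,\quad t^2 .$$
Its rigidity reduces to Levelt's theorem for ${}_3F_2$. The cohomology of $\mathcal E_t\otimes\chi(x)$, where $\chi$ is the quadratic Kummer sheaf, has dimension 56. Its symplectic form comes from the involution $x\mapsto t/x$, and we show that the multiplier is $\chi(dt)$ for a constant $d$. Putting $t=dT^2$ makes the multiplier trivial.

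It remains to prove density. Lawrence and Sawin [LS] use convolution groups to control monodromy for a *generic* twist, but we need the particular twist $\chi$. We compare the two cases by a weight argument.

**Notation.** From now on $G=E_7^{sc}$, with Lie algebra $\mathfrak g$ and 56-dimensional representation $V$. We put $\zeta=e^{2\pi i/3}$, view $\overline{\mathbb Q}$ inside $\mathbb C$, and fix an isomorphism of coefficient fields $\overline{\mathbb Q}_l\cong\mathbb C$.

## 2. Construction of a rigid loop

### 2.1. Some group-theoretic results

The group $G$ contains $H=(\mathrm{SL}(W)\times \mathrm{SL}(U))/\mu_3$, where $\dim W=3$, $\dim U=6$ and $\mu_3$ is diagonal. This is the centralizer of $s=(\zeta,1)$. The eigenspaces of $s$ for $1,\zeta,\zeta^2$ are
$$V=\Lambda^3U\oplus \mathrm{Hom}(U,W)\oplus \mathrm{Hom}(W,U),\qquad \mathfrak g=\mathfrak h\oplus\mathfrak g_1\oplus\mathfrak g_2,$$
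with $\mathfrak g_1=W\otimes\Lambda^2U$ and $\mathfrak g_2=\mathfrak g_1^*$.

Put $W_0=W$ and write $U=W_1\oplus W_2$ with $\dim W_i=3$. Let $\omega\in\mathfrak{sl}(U)$ act by $1/2$ on $W_1$ and by $-1/2$ on $W_2$. Then $\omega$ is a minuscule cocharacter of $G^{ad}$, and $\nu=2\omega$ is a cocharacter of $G$. Its centralizer $Z$ has type $E_6T_1$. Put $L=H\cap Z$. Let $N_\pm$ be the abelian unipotent groups of $\omega$-weight $\pm1$. We have
$$\mathfrak n_-=\mathrm{Hom}(W_1,W_2)\oplus (W\otimes\Lambda^2W_2)\oplus(W\otimes\Lambda^2W_1)^* .$$
An element of $\mathfrak n_-$ is *non-degenerate* if these three $3\times3$ blocks are invertible.

On $V$, the weight spaces of $\omega$ for $\pm3/2$ are the *extreme lines* $\Lambda^3W_1$ and $\Lambda^3W_2$. As a module for $\prod \mathrm{SL}(W_i)$, the weight space for $1/2$ is
$$\mathrm{Hom}(W_0,W_1)\oplus \mathrm{Hom}(W_1,W_2)\oplus \mathrm{Hom}(W_2,W_0),\tag{1}$$
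and the weight space for $-1/2$ is its dual.

An element of $E_6\subset Z$ permutes the $W_i$ cyclically. Its powers conjugate $s$, up to the center of $G$, to the elements $s_j=s\exp(2\pi ij\omega/3)$. So statements about $(s,W_0,W_1,W_2)$ also apply to $(s_j,W_j,W_{j+1},W_{j+2})$, with indices read modulo 3.

Fix $f=(f_0,f_1,f_2)\in L$, where $f_0=\mathrm{diag}(-1,-1,1)$ and each of $f_1,f_2$ has a single Jordan block, with eigenvalue $\zeta$.

**Lemma 2.1.** *For $\tau\in\mathbb C^\times$ and $e,e'\in\{\pm1\}$, the pair $(s^e\nu(\tau^{e'}),f^e)$ is $G$-conjugate to $(s\nu(\tau),f)$.*

*Proof.* Exchanging $W_1$ and $W_2$ inverts $\nu$ and preserves $s$ and the $L$-class of $f$. A representative of $-1$ in the Weyl group inverts $s$, $\nu$ and the $L$-class of $f$. ∎

Let $\mathcal C\subset \mathrm{SL}(U)$ be the class with Jordan blocks of sizes $2,1,1$ for the eigenvalue $-1$, and $1,1$ for the eigenvalue $1$.

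**Lemma 2.2.** *Consider the matrices*
$$h_U=h_+\begin{pmatrix}f_1&0\\0&f_2\end{pmatrix}h_-,\qquad h_+=\begin{pmatrix}1&p\\0&1\end{pmatrix},\quad h_-=\begin{pmatrix}1&0\\q&1\end{pmatrix},$$
*with $f_1,f_2$ varying in their conjugacy classes. Each satisfies $\mathrm{rk}(h_U+1)\ge3$. Up to $L$-conjugacy, exactly one lies in $\mathcal C$. For this one, $q$ is invertible, the three factors can be taken over $\mathbb Z[\zeta]$, and $h_U$ and $\nu(\mathbb G_m)$ generate a dense subgroup of $\mathrm{SL}(U)$.*

*Proof.* We have
$$h_+^{-1}(h_U+1)=\begin{pmatrix}f_1+1&-p\\ f_2q&f_2+1\end{pmatrix},$$
and the diagonal blocks are invertible. If the rank is 3, then $p$ and $q$ are invertible. Identify $W_2$ with $W_1$ so that $-p=f_1+1$. The rank condition becomes $f_2q=f_2+1$, and $h_U$ then acts on the image of $h_U+1$ as $-f_1f_2$. Thus $h_U\in\mathcal C$ exactly when $-f_1f_2$ is a reflection.

The characteristic polynomials of $f_1$ and $-f_2^{-1}$ are coprime. By Levelt's theorem [BH, §3], there is exactly one such pair differing by a reflection, up to conjugacy. It is irreducible and consists of companion matrices. This gives existence, uniqueness and integrality.

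Let $\Gamma$ be the closed subgroup generated by $h_U$ and $\nu(\mathbb G_m)$. A $\Gamma$-stable subspace is graded by $\nu$ and is stable under each of the three factors of $h_U$. So $\Gamma$ is irreducible. The group $\Gamma/\Gamma^0$ is generated by the semisimple part of $h_U$, an involution of trace $-2\ne0$. Hence $U$ is not induced from $\Gamma^0$, and $\Gamma^0$ is irreducible. As $\Gamma^0$ contains a transvection, it is $\mathrm{SL}_6$ or $\mathrm{Sp}_6$ [Ka1, Theorem 1.5]. In the second case $h_U$ is a similitude with multiplier $\pm1$, and $W_1,W_2$ are Lagrangian. Then $(f_1,f_2)$ has the same multiplier, which forces $\zeta^2=\pm1$, a contradiction. ∎

From now on $f_1,f_2$ are the integral matrices of this lemma.

**Lemma 2.3.** *Over any extension field of $\mathbb C$, if $x\in\mathfrak n_-$ is non-degenerate, then $\mathrm{SL}(U)$ and $\exp x$ generate a dense subgroup of $G$.*

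*Proof.* The spaces $\mathfrak g_1,\mathfrak g_2$ are isotypic components for $\mathrm{SL}(U)$. The component of $x$ in each has rank 3, so generates it as a module. Together $\mathfrak g_1$ and $\mathfrak g_2$ generate $\mathfrak g$. ∎

### 2.2. Twisted loops

Let $\Phi=\bigoplus\Phi_x$ be a vector space graded by points $x$ of the unit circle. Write $x=e^{2\pi i\langle x\rangle}$ with $\langle x\rangle\in(0,1]$. A matrix function of $u>0$ is *elementary* if its blocks have the form
$$C(u)_{x'x}=\delta_{x'x}+X_{x'x}\frac{u^{\langle x'/x\rangle}}{1-u}$$
and its limit $C(\infty)=\bigoplus(1-X_{xx})$ is invertible. Factor $X$ through its image $E$, so that $X_{x'x}=a_{x'}b_x$ with $a_x:E\to\Phi_x$ and $b_x:\Phi_x\to E$. Put $T_x=1-b_xa_x$; it is invertible. Order the points $x_1,\dots,x_m$ by argument and put $T=T_m\cdots T_1$.

**Lemma 2.4.** *The inverse $C^{-1}$ is elementary if and only if $T=1$.*

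*Proof.* Index points by real logarithms, $x=e^{2\pi iy}$. The column of $C-1$ belonging to $y$ is $\sum_{y'>y}u^{y'-y}a_{y'}b_y$. By the geometric series, the corresponding coefficients of $C^{-1}-1$ are
$$-a_{y'}\Big(\prod_{y<y''<y'}T_{y''}\Big)b_y .$$
They are periodic in $y'$ if $T=1$. Conversely, periodicity gives $a_i'(T-1)b_j'=0$ for all $i,j$, where $a_i'=a_iT_{i-1}\cdots T_1$ and $b_j'=T_m\cdots T_{j+1}b_j$. By induction on the index, the $a_i'$ have no common kernel and the images of the $b_j'$ span $E$. So $T=1$. ∎

Let $\mathcal Q$ be the variety of morphisms $Q:\mathbb P^1-\mu_3\to G$ such that
$$Q(0)=1,\qquad Q(\zeta w)=sQ(w)s^{-1},$$
and $Q$ has a simple pole on $V$ at $w=1$. The last condition says that the Cartan type of $Q$ at $1$ is a coroot, since the highest coroot is the only dominant cocharacter of $G$ whose largest weight on $V$ is 1.

We obtain examples from any subsystem subgroup $\mathrm{SL}_n$ on which $s$ acts by a diagonal matrix of order 3. Take an elementary function of $u=w^3$ with $\dim E=1$ and $T=1$. By Lemma 2.4 its determinant has no zero or pole away from $u=1$, so equals 1. Its Cartan type is a coroot, so it lies in $\mathcal Q$.

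The additive prototype of the next lemma is the relation between the moment maps of a Moore–Tachikawa variety [MT].

**Lemma 2.5.** *Let $Q\in\mathcal Q$ and write $Q(\infty)=(h_W,h_U)$. Let $\pi$ be the characteristic polynomial of $h_W$.*

1. *The element $(h_W^{-2},h_U)$ commutes with every $Q(w)$.*
2. *We have $\pi(h_U)=0$, and $h_U$ has characteristic polynomial $\pi^2$.*
3. *The operators $h_W\otimes1\otimes1$ and $1\otimes h_U\otimes1$ agree on $Q'(0)\in\mathfrak g_1\subset W\otimes U\otimes U$.*
4. *If $\lambda$ is a simple root of $\pi$, and $U_\lambda$ is the corresponding eigenspace of $h_U$, then $Q$ commutes with $\mathrm{SL}(U_\lambda)$.*

*Proof.* Morphisms $\mathbb P^1-\mu_3\to G$ that are trivial at 0 form an open subset of a product of three affine Grassmannians, namely the locus where the modified bundle on $\mathbb P^1$ is trivial. Passing to equivariant points identifies $\mathcal Q$ with an open subset of the orbit of the highest coroot in one affine Grassmannian. So $\mathcal Q$ is irreducible of dimension 34.

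Let $\epsilon_i$ and $\eta_j$ be the weights of $W$ and $U$. The roots $\beta_i=\epsilon_i+\eta_{2i-1}+\eta_{2i}$, for $i=1,2,3$, sum to zero and define a subgroup $\mathrm{SL}_3$. Its diagonal torus consists of the elements
$$\big(\mathrm{diag}(c_1,c_2,c_3),\ \mathrm{diag}(c_1,c_1,c_2,c_2,c_3,c_3)\big).$$
The construction above gives a 4-dimensional family of $\mathrm{SL}_3$-valued points of $\mathcal Q$, with $Q(\infty)$ arbitrary in this torus. All four assertions are immediate for them.

A general element of the torus has a centralizer of dimension 13 in $H$. So the $H$-conjugates of this family sweep out a set of dimension at least $43+4-13=34$. They are therefore dense, and the assertions follow by continuity. ∎

**Lemma 2.6.** *Suppose $\mathrm{rk}(h_U+1)\ge3$. There is $Q\in\mathcal Q$ with $Q(\infty)=(f_0,h_U)$ if and only if $h_U\in\mathcal C$. It is unique up to conjugation by the centralizer of $f_0$ in $\mathrm{SL}(W)$. If $h_U$ is defined over $\mathcal O=\mathbb Z_l[\zeta]$ with $l$ odd, we may take $Q\in G(\mathcal O[w,(1-w^3)^{-1}])$.*

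*Proof.* Suppose $Q$ exists. By Lemma 2.5(2), $U=U^-\oplus U^+$, where $\dim U^+=2$, $h_U=1$ on $U^+$, and $-h_U$ is unipotent on $U^-$. By Lemma 2.5(4), $Q$ takes values in the centralizer $\mathrm{Spin}_{12}$ of $\mathrm{SL}(U^+)$. The vector representation of this group has $s$-eigenspaces
$$Y_0=\Lambda^2U^-,\qquad Y_1=W,\qquad Y_2=W^*.$$
On this representation $Q$ and $Q^{-1}$ are elementary, with $\dim E=2$, because the Cartan type is a coroot. Write $a_i,b_i,T_i$ for the maps attached to $Y_i$.

The map $a_1b_1=1-f_0$ is twice a projector of rank 2. Hence $T_1=-1$, and likewise $T_2=-1$. Lemma 2.4 gives $b_0a_0=0$. So $a_0b_0=1-\Lambda^2h_U$ has square zero on $Y_0$, and $-h_U|_{U^-}$ is trivial or a transvection. The rank hypothesis excludes the first case. Thus $h_U\in\mathcal C$, and $a_0b_0$ has rank 2.

Each pair $(a_i,b_i)$ is now determined by $Q(\infty)$ up to $\mathrm{GL}(E)$. Use a change of basis of $E$ to fix $(a_0,b_0)$. Use the centralizer $\mathrm{GL}_2$ of $f_0$, which acts trivially on $Y_0$, to fix $(a_1,b_1)$. Since $Q'(0)$ is skew, its block $a_0b_2$ is determined by its block $a_1b_0$. This determines $b_2$, then $a_2$, and so $Q$.

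For existence, let $\alpha=\eta_3-\eta_2$. The roots $\alpha,\beta_1,\beta_2$ generate a subgroup $\mathrm{SL}_4$, on which $s$ acts as $\mathrm{diag}(1,1,\zeta,\zeta^2)$. Take $\dim E=1$, $a_1b_1=a_2b_2=2$, and $1-a_0b_0=x_\alpha(c)$, a root element with $c\ne0$. Then $T=1$. The limit is $\beta_3^\vee(-1)x_\alpha(c)$, which has the form $(f_0,h)$ with $h\in\mathcal C$.

If $l$ is odd, an $h_U$-stable lattice splits along $U^-\oplus U^+$. So $h_U$ is $\mathrm{SL}_6(\mathcal O)$-conjugate to such an $h$ with $c\in\mathcal O$. This gives integrality. ∎

### 2.3. Normalized loops

**Definition 2.7.** Let $\theta\in\mathbb R-\frac13\mathbb Z$. A *$\theta$-normalized loop* is a morphism $P:\mathbb G_m-\mu_3\to G$ such that $P(\zeta w)=sP(w)s^{-1}$, the poles of $P$ on $V$ at $\mu_3$ are at most simple, and
$$C(u)=\mathrm{Ad}(u^{\theta\omega})P(u^{1/3})\tag{2}$$
tends to $1$ as $u\to0$ and to $f$ as $u\to+\infty$.

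**Lemma 2.8.** *A normalized loop has Gauss decompositions $P=P_+P_0P_-=\tilde P_-\tilde P_0\tilde P_+$ with respect to $N_\pm$ and $Z$. The logarithm of each unipotent factor is a Laurent polynomial divided by $1-w^3$.*

*For $0<\theta<1/3$, the two limit conditions are equivalent to $P(0)\in N_+$ and $P(\infty)\in fN_-$. For $-1/3<\theta<0$, the same holds with $N_+$ and $N_-$ exchanged.*

*Proof.* The diagonal entry of $P$ on an extreme line is a rational function of $u=w^3$. It has at most one pole, which is simple, and it equals 1 at both $0$ and $\infty$. So it is identically 1, and the decompositions exist. The logarithms of the unipotent factors can be read off from the adjacent matrix entries of $P$.

The limit conditions say that $P_0(0)=1$, that $P_0(\infty)=f$, and that $w^{\pm3\theta}\log P_\pm\to0$ at both ends. The last assertions follow. ∎

For $0<\theta<1/3$, normalized loops are therefore exactly the loops
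$$P=h_+^{-1}Q,\qquad Q\in\mathcal Q,\quad Q(\infty)=h_+fh_-,\quad h_\pm\in N_\pm\cap \mathrm{SL}(U).\tag{3}$$
Lemmas 2.2 and 2.6 now give the following.

**Proposition 2.9.** *For $0<\theta<1/3$ there is a $\theta$-normalized loop, and any two are $L$-conjugate. For odd $l$ it can be taken with coefficients in $\mathbb Z_l[\zeta]$.*

We next move $\theta$ across $0$. In the notation of (3), put
$$y_0=(f_0^3,1,1),\qquad r_0=y_0^{-1}h_+fh_- .$$
By Lemma 2.5(1), $r_0$ commutes with $Q$. Evaluating at $0$ and $\infty$ shows that
$$P^\flat=h_+Ph_-^{-1},\qquad P^{\flat\flat}=h_-P^\flat\,(f^{-1}h_+^{-1}f)\tag{4}$$
are normalized on $(-\frac13,0)$ and $(0,\frac13)$ respectively. As $y_0$ commutes with $h_\pm$ and $f$,
$$P^{\flat\flat}=h_-Q\,r_0^{-1}y_0^{-1}f=h_-r_0^{-1}Q\,y_0^{-1}f=\mathrm{Ad}(y_0f^{-1})P.\tag{5}$$

The same formulas apply at $\theta=j/3$, to $\mathrm{Ad}(w^{j\omega})P$ and $s_j$. Taking $j=-1,-2$ in turn, we get normalized loops on the next two intervals, and elements $y_j=f_j^3\in \mathrm{SL}(W_j)$ and $r_j$.

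**Lemma 2.10.** *For all these loops, $\log P_-(w)$ is non-degenerate whenever $w\neq0$ and $w^3\neq1$. The element $r_0$ is the commuting product of a root element and an involution $\sigma$ of trace $-8$ on $V$. The elements $r_{-1},r_{-2}$ are unipotent, and their Jordan blocks on $V$ have odd size.*

*Proof.* On $(0,\frac13)$ we have
$$(1-w^3)\log P_-=x_1w+x_2w^2+x_3w^3,$$
with $x_1\in\mathfrak g_1$, $x_2\in\mathfrak g_2$ and $x_3=-q$. The row of $P$ belonging to $\Lambda^3W_2$ equals that of $P_-$ and has a simple pole. So this row of $(x_1+x_2+x_3)^2$ vanishes. Restricted to $\Lambda^2W_1\otimes W_2$, this says that $\Lambda^2x_3$ is a multiple of the contraction of $x_1$ with $x_2$ over $W$. Since $q$ is invertible, so are $x_1$ and $x_2$. The passage from $P$ to $P^\flat$ does not change the residue of $\log P_-$ at $w=1$. This gives non-degeneracy on every interval.

We have $r_0=(1,h_U)$ with $h_U\in\mathcal C$, which gives the second assertion.

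For $j=-1,-2$, apply Lemma 2.5 with $h_W=f_j$. By (2), $(h_U-\zeta)^3=0$. The map $Q'(0):W^*\to\Lambda^2U$ is injective, since its component in $\mathfrak n_-$ is the invertible block $x_1$. By (3), $\mathrm{Im}(h_U-\zeta)^2\otimes U$ contains a nonzero alternating tensor. So $(h_U-\zeta)^2$ has rank at least 2, and $h_U$ has two blocks of size 3. Thus $r_j$ is unipotent in $H$, with odd blocks on $W$ and $U$, and hence on $V$. ∎

## 3. The Mellin transform and rigidity

### 3.1. Connection matrices

Let $\mathcal P$ be the category of perverse sheaves on $\mathbb C^\times$, modulo the lisse ones. Under multiplicative convolution it is neutral Tannakian. The unit is $\delta_1$, and the dual of $K$ is $\mathrm{inv}^*DK$ ([GL], [Ka3]; see [Kr] for complex coefficients).

We need a topological form of Birkhoff's connection matrix. Compare [PS] for difference equations, and [DHMS] for the additive case.

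Let $\mathcal L_u$ be the Kummer local system with parameter $u$, and put $H_u(K)=H^0(\mathbb C^\times,K\otimes\mathcal L_u)$. A logarithm $y$ of $x=e^{2\pi iy}$ trivializes $\mathcal L_u$ along $x\mathbb R_{>0}$. Our convention is that $y\mapsto y+1$ multiplies this trivialization by $u$.

Suppose that the singular points of $K$ lie on the unit circle. This property is stable under convolution. Let $\Phi_x^+$ and $\Phi_x^-$ be the groups $H^0(\mathbb C^\times,K)$ with supports in the rays $x[1,\infty)$ and $x(0,1]$. Both are models of the vanishing cycles at $x$. A logarithm $y$ gives maps $\iota_y^\pm:\Phi^\pm_x\to H_u(K)$.

The complement of the outward rays retracts onto a circle around $0$, on which $K\otimes\mathcal L_u$ has no cohomology for general $u$. The inward rays behave similarly. So for general $u>0$ the maps
$$\iota^\pm=\sum_x u^{-y}\iota_y^\pm:\bigoplus_x\Phi_x^\pm\to H_u(K)$$
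are isomorphisms, independent of the logarithms.

Identify $\Phi_x^+$ with $\Phi_x^-$ by turning the ray through the side of larger argument, and write $\Phi=\bigoplus\Phi_x$. The *connection matrix* is $C_K(u)=(\iota^-)^{-1}\iota^+$. Let $g_K$ act on $\Phi_x$ by the scalar $x$.

By [GMV], $K$ is equivalent to the following data: the local system $E$ on $|x|>1$, the spaces $\Phi_x$, and maps $a_x:E\to\Phi_x$ and $b_x:\Phi_x\to E$ with $1-a_xb_x$ invertible. Let $\ell_{y\pm}(e)\in H_u(K)$ be the class supported on a radial line just after or before $y$, with coefficient $e\in E$. With suitable signs, $a_x$ and $b_x$ are characterized by
$$\iota_y^+(v)=\iota_y^-(v)+\ell_{y+}(b_xv),\qquad \ell_{y-}(e)=\ell_{y+}(e)+\iota_y^-(a_xe).$$
Here $1-a_xb_x$ is the monodromy on $\Phi_x$, for one fixed orientation, and $1-b_xa_x$ is the local monodromy on $E$. Pushing the radial line repeatedly around the circle gives, for small $u$ and $v\in\Phi_x$,
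$$C_K(u)v=v+\sum_{y'>y}u^{y'-y}a_{y'}b_yv.\tag{6}$$
In this sum $b_yv$ is continued from $y$ to $y'$ outside the unit circle.

**Proposition 3.1.** *The functor $\Phi$ is a fibre functor on the subcategory generated by $K$. The operator $g_K$ and the general $C_K(u)$ belong to its Tannakian group. Any tensor fixed by these operators is fixed by that group.*

*Proof.* The product of two outward rays is an outward ray. Exterior products therefore give graded maps $\Phi^+(K')\otimes\Phi^+(K'')\to\Phi^+(K'*K'')$. Under $\iota^+$ these are the Künneth isomorphisms for $H_u$. So $\Phi^+$ is a graded fibre functor. The same holds for $\Phi^-$, and $C(u)$ is a tensor isomorphism between them. By (6), our identification of $\Phi^+$ with $\Phi^-$ is $\lim_{u\to0}C(u)$, so it is a tensor isomorphism too. This proves the first two assertions.

Let $v\in\Phi_1(K')$ be fixed by all $C_{K'}(u)$. By (6), the continuations of $b_1v$ span a sub-local system of $E$ killed by every $a_x$. This defines a lisse subobject of $K'$. In the quotient we have $b_1v=0$, so $v$ comes from a morphism $\delta_1\to K'$ in $\mathcal P$. ∎

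### 3.2. A rigid sheaf

Put $\tau_0=(12+5i)/13=e^{\pi i\theta_0}$, with $0<\theta_0<1/6$. It is not a root of unity. So $g_0=s\nu(\tau_0)$ has centralizer $L$, and the closed subgroup it generates contains $s$ and $\nu(\mathbb G_m)$.

Let $P$ be the loop of Proposition 2.9, and grade $V$ by the eigenvalues of $g_0$. The function (2) is elementary, and so is its inverse, since $V$ is symplectic. The data $(E,a_x,b_x)$ of §2.2, with $E$ constant, define a perverse sheaf $M$ with connection matrix (2). Its generic rank is 12, the multiplicity of the weight 1 of a coroot on $V$. Its monodromy is trivial at $\infty$ by construction, and at $0$ by Lemma 2.4.

By Proposition 3.1, the Tannakian group of $M$ fixes all $G$-invariant tensors, so it lies in $G$. It contains $\nu(\mathbb G_m)$ and every $P(w)$, hence $Q(\infty)$ and the Gauss factors of $P(w)$. By Lemmas 2.2, 2.3 and 2.10 it equals $G$.

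A subobject of $M$ thus has $\Phi=0$ or $\Phi=V$. The $a_x$ have no common kernel, and the images of the $b_x$ span $E$. So $M$ is irreducible. Since $V$ is self-dual, $M\cong\mathrm{inv}^*DM$.

**Definition 3.2.** Let $g,f'\in G$ commute, with $g$ semisimple. An irreducible perverse sheaf $K$, with trivial monodromy at $0$ and $\infty$, has *type $(g,f')$* if:

* there is an exact tensor functor $R\mapsto K_R$ from $\mathrm{Rep}\,G$ to $\mathcal P$ with $K_V=K$, such that $\dim\Phi_x(K_R)$ is the multiplicity of $x$ as an eigenvalue of $g$ on $R$;
* the monodromy on $\Phi_x(K)$ is conjugate to the action of $f'$ on the $x$-eigenspace of $g$ in $V$.

**Theorem 3.3.** *The sheaf $M$ is the only sheaf of type $(g_0,f)$.*

*Proof.* Let $K$ have this type. Identify $R\mapsto\Phi(K_R)$ with the forgetful functor. Then $g_K$ and $C_K(u)$ lie in $G$. The elements $g_K$ and $g_0$ have the same trace on every $R$, so we may assume $g_K=g_0$. By (6), $C_K$ is elementary. Its limit $f'=(f_0',f_1',f_2')\in L$ has the same Jordan form as $f$ on each eigenspace of $g_0$ in $V$.

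The extreme lines give $\det f_i'=1$. Now use (1). On $\mathrm{Hom}(W_1,W_2)$, the element $f'$ is unipotent with a block of size 5. So $f_1'$ and $f_2'$ are single blocks with a common eigenvalue in $\mu_3$. Multiplying by the diagonal $\mu_3$, we may take this eigenvalue to be $\zeta$. The action on $\mathrm{Hom}(W_0,W_1)$ then shows that $f_0'$ is conjugate to $f_0$. So we may assume $f'=f$.

Now $C_K$ comes from a $\theta_0$-normalized loop. By Proposition 2.9, it is $L$-conjugate to $C_M$. As $K$ is irreducible, its data $(E,a_x,b_x)$ are the factorization of $X$ through its image. Hence $K\cong M$. ∎

### 3.3. Moving the singular points

The singular points of $M$ have logarithms $j/3+m\theta_0$, where $m$ is an $\omega$-weight. Replace $\theta_0$ by a variable $\theta$ moving along a path in $\mathbb C-\frac16\mathbb Z$. The points stay distinct, and isotopy transports $M$ to a sheaf $M_\theta$. The translate of $M_\theta$ by $e^{\pi i\theta}$ has singular set
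$$\Sigma_t=\{t^{-1},t^2\}\cup\mu_3\cup t\mu_3,\qquad t=e^{2\pi i\theta}.$$
Put $B=\mathbb G_m-\mu_6$ and $\mathcal X=\{(t,x)\in B\times\mathbb G_m:x\notin\Sigma_t\}$. Both are defined over $\mathbb Q$.

The local monodromies at $t^{-1}$ and $t^2$ are transvections, since $f$ is trivial on the extreme lines. For a local system on $\mathcal X$ with this property, the images of the logarithms of these transvections are rank one local systems on $B$. We denote them by $\lambda_-$ and $\lambda_+$ respectively.

When no two singular points have the same argument, we frame $H_u(M_\theta)$ by the maps $w^{-j}\iota^\pm_{j/3+m\theta}$, where $u=w^3$. These two frames are valid over the ring $\mathbb C[w^{\pm1},(1-w^3)^{-1}]$, because the monodromy at $0$ and $\infty$ is trivial. At $\theta_0$, the matrix comparing them is $P$.

**Proposition 3.4.** *The translates of the $M_\theta$ are the fibres of a local system $\mathcal E$ on $\mathcal X(\mathbb C)$ with $\lambda_-$ and $\lambda_+$ trivial. Take a real base point $\theta$ with normalized loop $P$. Let $\rho_u^\pm$ be the projective monodromy of $H_u(M_\theta)$ over $B$ in the two frames. It takes values in $G^{ad}$ and is unramified at $-\mu_3$. For suitably oriented loops:*

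1. *Around $0$, $\rho_u^+=P_-^{-1}u^\omega P_-$ and $\rho_u^-=P_+u^\omega P_+^{-1}$.*
2. *Around $\infty$, $\rho_u^+=\tilde P_+^{-1}u^\omega\tilde P_+$ and $\rho_u^-=\tilde P_-u^\omega\tilde P_-^{-1}$.*
3. *Around $\zeta^j$, both are conjugate to $r_j$. If $\theta$ lies in the interval just to the right of $j/3$, then $\rho_u^+=\mathrm{Ad}(w^{-j\omega})r_j\in N_+fy_j^{-1}N_-$ and $\rho_u^-\in N_-fy_j^{-1}N_+$. If $\theta$ lies in the interval just to the left, these two cells are exchanged.*

*Proof.* Move $\theta$ between two real values through the upper half-plane. Points of larger weight are then closer to the origin. When an outward ray sweeps across another singular point, its class changes by classes of smaller weight. For an inward ray it changes by classes of larger weight. So $P$ becomes $n_+Pn_-$, and the frame $\iota^+$ becomes $\iota^+n_-$. Here $n_\pm\in \mathrm{GL}(V)$ are block unitriangular, with Laurent polynomial entries.

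By (6), the new matrix satisfies the limit conditions at the endpoint. These conditions determine $n_\pm$. Indeed, if $P_1$ and $n_+P_1n_-$ both satisfy them, uniqueness of the Gauss decomposition shows that $\mathrm{Ad}(u^{\theta\omega})n_\pm\to1$ at both $0$ and $\infty$. This forces $n_\pm=1$. The lower half-plane is symmetric. It therefore suffices to exhibit one solution for each path.

Near $\theta\in\frac16+\frac13\mathbb Z$, the loop $P$ is normalized on both sides, so nothing changes.

A full turn around $\theta=0$ is given by (4). By (5), it returns an isomorphic sheaf, and the isomorphism acts on $\Phi$ by $fy_0^{-1}$. The frame $\iota^+$ is multiplied by $Q(\infty)^{-1}f$, so the monodromy is $Q(\infty)^{-1}y_0=r_0^{-1}$. In the frame $\iota^-$, the element $r_0$ becomes $h_+^{-1}r_0h_+$. In the two frames to the left of $0$ it becomes $h_-r_0h_-^{-1}$ and $r_0$. This proves (3) for $j=0$, and the other $j$ are identical.

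For the path from $\theta$ to $\theta+1$ in the upper half-plane, the solution is $\mathrm{Ad}(u^{-\omega})P$. Indeed,
$$n_-=P_-^{-1}\,\mathrm{Ad}(u^{-\omega})P_-=\exp((u-1)\log P_-)$$
is a Laurent polynomial by Lemma 2.8, and similarly for $n_+$. The connection matrix (2) is unchanged. The monodromy is $n_-u^{-\omega}=P_-^{-1}u^{-\omega}P_-$. This proves (1), and (2) is symmetric.

Thus each generator of $\pi_1(B)$ returns an isomorphic sheaf, by an isomorphism that is the identity on both extreme lines. By irreducibility such an isomorphism is unique. These isomorphisms define $\mathcal E$. ∎

## 4. The group $E_7^{sc}$ as a monodromy group

### 4.1. Descent to $\mathbb Q$

Let $l$ be odd. By Proposition 2.9, the matrix $X$ of $M$ preserves a graded $\mathbb Z_l[\zeta]$-lattice in $V$. The image of this lattice under $X$ is stable under every $T_x$. So a fibre of $\mathcal E$ has bounded monodromy.

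The group $\pi_1(\mathcal X)$ is generated by the fundamental group of a fibre and by loops running alongside $x=t^{-1}$. These loops normalize the former group and fix $\lambda_-$. The normalizer of a bounded irreducible group is bounded modulo scalars. Hence $\mathcal E$ has bounded monodromy, and it is a lisse $\overline{\mathbb Q}_l$-sheaf on $\mathcal X_{\overline{\mathbb Q}}$.

We will use the following consequence of Schur's lemma.

$(*)$ *If two lisse sheaves on $\mathcal X$ are irreducible and isomorphic on one geometric fibre, then they differ by a rank one sheaf from $B$.*

**Proposition 4.1.** *The sheaf $\mathcal E$ descends to $\mathcal X$ over $\mathbb Q$, with $\lambda_-$ trivial and $\lambda_+=\chi(d)$ for some $d\in\mathbb Q^\times$. Here $\chi(d)$ is the character of $\mathbb Q(\sqrt d)$.*

*Proof.* Let $\gamma\in\Gamma_{\mathbb Q}$, with $\gamma\zeta=\zeta^e$ and $\gamma\tau_0=\tau_0^{e'}$. Conjugation by $\gamma$ commutes with convolution. It moves the singular points by $\gamma$ and acts on local monodromy through the cyclotomic character. The eigenvalues of $f$ lie in $\mu_6$, so $\gamma M$ has type $(s^e\nu(\tau_0^{e'}),f^e)$. By Lemma 2.1 and Theorem 3.3, $\gamma M\cong M$. The sheaf $M_{-\theta_0}$, whose loop is $P^\flat$, has type $(s\nu(\tau_0^{-1}),f)$. So it too is isomorphic to $M$.

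It follows that $\gamma\mathcal E$ and $\mathcal E$ agree on the fibre at $t_0=\tau_0^2$. By $(*)$ and the triviality of $\lambda_-$, they are isomorphic. Schur's lemma extends the projective monodromy continuously to $\pi_1(\mathcal X_{\mathbb Q})$. Tate's theorem $H^2(\Gamma_{\mathbb Q},\mathbb Q/\mathbb Z)=0$ then gives a descent of $\mathcal E$. Twist it so that $\lambda_-$ is trivial. By Proposition 3.4, $\lambda_+$ is a character $\psi$ of $\Gamma_{\mathbb Q}$.

The involution $n(t,x)=(1/t,x/t)$ of $\mathcal X$ exchanges the divisors $x=t^{-1}$ and $x=t^2$. Since $M_{-\theta_0}\cong M$, $(*)$ gives $n^*\mathcal E\cong\mathcal E\otimes\eta$. Comparing $\lambda_-$ gives $\eta=\psi$. Comparing $\lambda_+$ gives $\psi\eta=1$. Hence $\psi^2=1$. ∎

Let $\mathcal V$ be the lisse sheaf of rank 56 on $B$ with stalks
$$\mathcal V_t=H^1\big(\mathbb P^1_{\overline{\mathbb Q}},\,j_*(\mathcal E_t\otimes\chi(x))\big)(1).$$
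Its projective geometric monodromy is $\rho_{-1}$.

**Proposition 4.2.** *The sheaf $\mathcal V$ extends to $B$ over $\mathbb Z[1/N]$ for some $N$, and is pure of weight 0 there. Its stalks at rational points are de Rham at $l$. Moreover*
$$\mathcal V^\vee\cong\mathcal V\otimes\chi(dt).\tag{7}$$

*Proof.* A geometrically irreducible lisse sheaf over a number field extends to a model over a ring of $S$-integers [Pet, Theorem 2]. Apply this to $\mathcal E$. The extension is tame along the boundary, so $\mathcal V$ extends too.

Enlarge $N$ so that the fibres of $\mathcal E$ over closed points are geometrically irreducible. Each is then pure of some weight, by [Laf]. The line $\lambda_-$ has weight one less [Del, 1.8.4], so that weight is 1. By [Del, 3.2.3], $\mathcal V$ has weight 0.

Let $t\in B(\mathbb Q)$. By [Pet, Theorem 1], the geometrically irreducible sheaf $\mathcal E_t$ becomes de Rham after a twist by a character $\xi$ of $\Gamma_{\mathbb Q_l}$. The cohomology of a de Rham local system on a smooth variety is de Rham [DLLZ, Theorem 1.1]. The residue map at $x=t^{-1}$ is surjective, and it exhibits a Tate twist of $\lambda_-\otimes\xi=\xi$ as a quotient of $H^1(\mathcal X_t,\mathcal E_t\otimes\xi)$. So $\xi$ is de Rham, and hence so is $\mathcal E_t$. The same theorem now applies to $\mathcal V_t\subset H^1(\mathcal X_t,\mathcal E_t\otimes\chi(x))(1)$.

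Finally, let $i(t,x)=(t,t/x)$. The self-duality of $M$ and $(*)$ give $i^*\mathcal E^\vee\cong\mathcal E\otimes\eta$. The logarithm of a transvection identifies its coimage with $\lambda_\pm(-1)$, so
$$\lambda_\pm(\mathcal E^\vee)=\lambda_\pm(\mathcal E)^\vee(1).\tag{8}$$
As $i$ exchanges the two divisors, we get $\eta=\chi(d)(1)$. Poincaré duality and the substitution $x\mapsto t/x$ give
$$\mathcal V^\vee=H^1\big(j_*(\mathcal E^\vee\otimes\chi(x))\big)\cong H^1\big(j_*(\mathcal E\otimes\eta\otimes\chi(t/x))\big)=\mathcal V\otimes\chi(dt).\qquad∎$$

### 4.2. Zariski density

Let $S\subset G^{ad}$ be the Zariski closure of the image of $\rho_{-1}^+$, taking $w=-1$. Pure lisse sheaves are geometrically semisimple [Del, 3.4.1]. So $S$ is reductive, by tame specialization.

By Proposition 3.4, the local monodromies at $0$ and $\infty$ are involutions $\gamma_0=\omega_0(-1)$ and $\gamma_\infty=\omega_\infty(-1)$, where $\omega_0,\omega_\infty$ are conjugates of $\omega$. Each has trace 25 on $\mathfrak g$. Its cocharacter spans the connected center of its connected centralizer.

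We first treat a generic twist. Put $F=\mathbb C((\varepsilon))$, $w=-e^{\varepsilon/3}$ and $u=-e^\varepsilon$.

**Lemma 4.3.** *(a) In any representation of $G^{ad}$ over $F$, a vector fixed by $\rho_u$ is fixed by $G^{ad}$.*

*(b) The representations $\rho_u$ and $\rho_{1/u}$ on $\mathfrak g_F$ are not isomorphic.*

*Proof.* (a) Use $\rho_u^+$ at $\theta_0$, and let $v$ be fixed. As $u$ has infinite order, both $P_-v$ and $\tilde P_+v$ have $\omega$-weight zero. So the weights of $v$ are both $\le0$ and $\ge0$. Hence $v$ has weight zero and $P_-v=v$. Also $r_0v=v$. Now apply Lemmas 2.2, 2.3 and 2.10.

(b) By (a), the invariant bracket on $\mathfrak g_F$ is unique up to a scalar. So an isomorphism can be rescaled to an element $z\in G^{ad}(F)$. Take the base point in $(-\frac13,0)$, and let $z$ conjugate $\rho_u^+$ to $\rho_{1/u}^-$.

By Proposition 3.4(1) and (2), $z$ exchanges the parabolic subgroups $ZN_-$ and $ZN_+$. So it inverts $\omega$. By Proposition 3.4(3) and uniqueness of the Gauss decomposition, $z$ commutes with $fy_0^{-1}$ and $fy_{-1}^{-1}$. These elements lie in $E_6\subset Z$, which injects into $G^{ad}$, so a lift of $z$ to $G(\overline F)$ commutes with them too.

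Now $y_0$ is semisimple and $y_{-1}$ is unipotent. The Jordan decomposition of $y_0y_{-1}^{-1}$ shows that the lift commutes with $y_0$, $y_{-1}$ and $f$. It therefore preserves $(y_0-1)(y_{-1}-1)V$ and exchanges the two nonzero weight components of this space. These lie in $\mathrm{Hom}(W_2,W_0)$ and $\mathrm{Hom}(W_0,W_2)$. The only eigenvalue of $f$ is $-\zeta^{-1}$ on the first component and $-\zeta$ on the second, a contradiction. ∎

**Lemma 4.4.** *Let $\delta=\pm1$. Let $e$ be a linear endomorphism of $\mathrm{End}\,V$ that commutes with $S$ and intertwines $\omega_0$ with $\delta\omega_0$ and $\omega_\infty$ with $\delta\omega_\infty$. Then $e$ lifts over $\mathbb C[[\varepsilon]]$ to a map intertwining the actions of $\rho_u$ and $\rho_{u^\delta}$ on $\mathrm{End}\,V$.*

*Proof.* Let $\Lambda_n=\overline{\mathbb Q}_l[\varepsilon]/\varepsilon^n$, with Galois acting on $\varepsilon$ by the cyclotomic character. Let $\mathrm{Log}_n$ be the $(n-1)$-st symmetric power of the Kummer extension of $\overline{\mathbb Q}_l$ by $\overline{\mathbb Q}_l(1)$ on $\mathbb G_m$. It is free of rank one over $\Lambda_n$, with geometric monodromy $e^\varepsilon$.

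Replace $\chi$ by $\chi\otimes \mathrm{Log}_n$ in the definition of $\mathcal V$. This gives a sheaf $\mathcal V_n$ with projective geometric monodromy $\rho_u$ modulo $\varepsilon^n$. Let $\mathcal V_n^\delta$ be the same sheaf with $\varepsilon$ acting as $\delta\varepsilon$. Form over $\Lambda_n$ the sheaf
$$\mathcal T_n=\mathrm{Hom}(\mathrm{End}\,\mathcal V_n,\mathrm{End}\,\mathcal V_n^\delta).$$

Extend $\mathcal T_n$ to $\mathbb P^1$ by taking as stalk, at each puncture, the image of the inertia invariants of $\mathcal T_{n+1}$. At $\mu_6$, the local monodromy is conjugate to a constant. At $0$ and $\infty$, it is diagonalizable with eigenvalues $u^m$, and $u^m-1$ has valuation at most 1 for $m\ne0$. So the stalk there is the part with $m=0$. All the stalks are therefore free over $\Lambda_n$, and we have exact sequences on $\mathbb P^1$
$$0\to\mathcal T_1(n)\to\mathcal T_{n+1}\to\mathcal T_n\to0 .$$
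The hypothesis says that $e\in H^0(\mathbb P^1_{\overline{\mathbb Q}},\mathcal T_1)$.

Consider Frobenius at a good prime. Its weights on $H^0(\mathcal T_n)$ are at least $2-2n$. The group $H^1(\mathcal T_1(n))$ is a quotient of $H^1_c(B_{\overline{\mathbb Q}},\mathcal T_1)(n)$, so its weights are at most $1-2n$ [Del, 3.3.1]. The connecting maps therefore vanish, and $e$ lifts to every level. ∎

**Corollary 4.5.** *(A) No nonzero proper subspace of $\mathfrak g$ that is non-degenerate for the Killing form is stable under $S$, $\omega_0$ and $\omega_\infty$.*

*(B) No $z\in G^{ad}$ centralizes $S$ and inverts both $\omega_0$ and $\omega_\infty$.*

*Proof.* For (A), apply Lemma 4.4 with $\delta=1$ to the orthogonal projection of $\mathrm{End}\,V$ onto the subspace. By Lemma 4.3(a), the subspace is an ideal, which is impossible. For (B), apply Lemma 4.4 with $\delta=-1$ to $\mathrm{Ad}\,z$. Restricting and projecting to $\mathfrak g$ gives an isomorphism that contradicts Lemma 4.3(b). ∎

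**Proposition 4.6.** *We have $S=G^{ad}$.*

*Proof.* By Lemma 2.10, $S$ contains a root element. Modulo the normal subgroup generated by unipotent elements, $S$ is generated by conjugates of the three involutions $\gamma_0,\gamma_\infty,\sigma$, and their product is 1. In particular $S/S^0$ is an elementary abelian 2-group.

Suppose $S\neq G^{ad}$. If $S$ lies in a proper parabolic subgroup, then it lies in a Levi subgroup, being reductive. Otherwise we use the classification of maximal closed subgroups of positive dimension ([Dy], [LiS]). The non-parabolic ones containing a root element are
$$A_1D_6,\quad A_1^3D_4.S_3,\quad A_1^7.\mathrm{GL}_3(\mathbb F_2),\quad A_2A_5.2,\quad A_7.2,\quad E_6T_1.2,\quad G_2C_3,\quad A_1F_4 .$$
We exclude these in turn, using one observation. Suppose $S$ normalizes a proper connected reductive subgroup $J$ of maximal rank. If $\gamma_0\in J$, then a maximal torus of $J$ through $\gamma_0$ contains the image of $\omega_0$. The same holds at $\infty$. So by (A), $\gamma_0$ and $\gamma_\infty$ cannot both lie in $J$.

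*Levi subgroups and the first three groups.* The observation excludes Levi subgroups and $A_1D_6$. In the next two groups, the 2-group $S/S^0$ permutes an odd number of factors $A_1$, so it fixes one. Then $S$ lies in the normalizer $A_1D_6$ of that factor.

*The group $A_2A_5.2$.* An involution outside the identity component exchanges $\mathfrak g_1$ and $\mathfrak g_2$, and is outer on both factors. Its trace on $\mathfrak g$ is $-2+7$ or $-2-5$, and never 25. So $\gamma_0$ and $\gamma_\infty$ lie in the identity component, which is excluded.

*The groups $A_7.2$ and $E_6T_1.2$.* Each is the centralizer of an involution $z$. Let $J$ be its identity component. The lifts to $G$ of elements outside $J$ anticommute with a lift of $z$, so they have trace 0 on $V$. Hence $\sigma\in J$. By the product relation and the observation, neither $\gamma_0$ nor $\gamma_\infty$ lies in $J$. Since $z$ centralizes $\gamma_0$, it sends $\omega_0$ to $\pm\omega_0$, and the plus sign would put $\gamma_0$ in $J$. So $z$ inverts $\omega_0$, and likewise $\omega_\infty$. This contradicts (B).

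*The group $G_2C_3=G_2\times \mathrm{PSp}_6$.* Here $\mathfrak g=\mathfrak g(G_2)\oplus\mathfrak{sp}_6\oplus(7\otimes14)$. An involution of $G_2$ has traces $(-2,-1)$ on $(\mathfrak g(G_2),7)$. The two classes of involutions in $\mathrm{PSp}_6$ have traces $(5,-2)$ and $(-3,2)$ on $(\mathfrak{sp}_6,14)$. So the only involutions of trace 25 are $(1,\omega'(-1))$, with $\omega'$ a minuscule cocharacter of $\mathrm{PSp}_6$. The centralizer of $\omega'$ in $\mathfrak g$ has dimension 79, so it equals that of $\omega'(-1)$. Thus $\omega_0$ and $\omega_\infty$ take values in $G_2C_3$, contradicting (A).

*The group $A_1F_4=\mathrm{PGL}_2\times F_4$.* Here $V=\mathrm{Sym}^3\oplus(2\otimes26)$. A unipotent element with nontrivial image in $\mathrm{PGL}_2$ has a Jordan block of size 4 on $V$. By Lemma 2.10, the elements $r_{-1}$, $r_{-2}$ and the unipotent part of $r_0$ have no such block. The image of $S$ in $\mathrm{PGL}_2$ is thus generated by three elements of order at most 2 with product 1. It therefore normalizes a maximal torus of $\mathrm{PGL}_2$. The centralizer of that torus in $G^{ad}$ is $E_6T_1$, and we are in an earlier case. ∎

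### 4.3. Proofs of Theorems 1.1 and 1.2

Pull $\mathcal V$ back to $B_d$ along $t=dT^2$. By Proposition 4.6, the Zariski closure of the geometric monodromy lies in $\mathbb G_m\cdot G$ and has derived group $G$. The arithmetic monodromy normalizes $G$, which has no outer automorphisms. So it also lies in $\mathbb G_m\cdot G$.

By (7), the arithmetic monodromy preserves a non-degenerate bilinear form, necessarily the $G$-invariant one. Since $-1\in G$, it lies in $G$. Together with Proposition 4.2, this proves Theorem 1.2.

On $B_d^n$, the product of $n$ copies of this representation has dense image in $G^n$. By Hilbert irreducibility for compact $l$-adic Lie groups [Se, §10.6], the specialization at any rational point outside a thin set has the same image. This gives a geometric representation with dense image in $G^n$. Its $n$ components are pairwise non-conjugate. As $n$ is arbitrary, Theorem 1.1 follows. ∎

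## 5. The groups $2.E_7(l)$ as Galois groups

**Lemma 5.1.** *On $B_d$, the topological monodromy of $\mathcal V$ has traces in $\mathbb Q$, and the arithmetic monodromy has traces in $\mathbb Q_l$.*

*Proof.* Let $\alpha$ be an automorphism of the coefficient field. Then $\alpha M$ has type $(g_0,f)$ or $(g_0,f^{-1})$. In the second case, $\mathrm{inv}^*\alpha M$ has type $(g_0^{-1},f^{-1})$. By Lemma 2.1 and Theorem 3.3, $\alpha M$ is isomorphic to $M$ or to $\mathrm{inv}^*M\cong DM$.

By $(*)$ and (8), $\alpha\mathcal E$ is then isomorphic to $\mathcal E$ or to $\mathcal E^\vee(-1)$. This holds topologically for every $\alpha$, and over $\mathbb Q$ for $\alpha\in \mathrm{Gal}(\overline{\mathbb Q}_l/\mathbb Q_l)$. Hence $\alpha\mathcal V$ is isomorphic to $\mathcal V$ or to $\mathcal V^\vee$. These agree on $B_d$, by (7). ∎

*Proof of Theorem 1.3.* The topological monodromy group $\Delta\subset G(\mathbb C)$ on $B_d$ is finitely generated and Zariski-dense, and it does not depend on $l$ or $d$. By Lemma 5.1, its $\mathbb Q$-span $A$ is a $\mathbb Q$-form of $\mathrm{End}\,V$. Its Zariski closure in $A^\times$ is a $\mathbb Q$-form of $G$, which is split at almost all primes. By strong approximation [MVW], for almost all $l$ the $l$-adic closure of $\Delta$ is the hyperspecial subgroup $G(\mathbb Z_l)$. This closure is the geometric monodromy group.

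If $\gamma$ lies in the arithmetic monodromy group, then $\mathrm{tr}(\gamma\delta)\in\mathbb Q_l$ for all $\delta\in\Delta$. So $\gamma\in A\otimes\mathbb Q_l$. The arithmetic monodromy group is thus a compact subgroup of $G(\mathbb Q_l)$ containing the maximal compact subgroup $G(\mathbb Z_l)$, and the two are equal.

The equality of the geometric and arithmetic groups means that the corresponding extension of $\mathbb Q(T)$ is regular. Hilbert irreducibility gives the assertions over $\mathbb Q$. ∎
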